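\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\sn}{\mathfrak{S}_n}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\cj}{\mathcal{J}}
\newcommand{\cf}{\mathcal{F}}
\newcommand{\fnrk}{F_n^{(r,k)}}
\newcommand{\mnrk}{M_n^{(r,k)}}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dinv}{dinv}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}

\title{Diagonal Coinvariants for $(r,k)$-Parking Functions}
\author{Claude}
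\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Haiman proved that the ring of diagonal coinvariants affords, up to sign, the action of $\sn$ on parking functions, and the shuffle theorem describes its two gradings. We extend both results to $(r,k)$-parking functions for all $r,k\ge1$. We define a $\mathrm{GL}_2\times\sn$-module of dimension $k(rn+k)^{n-1}$ and show that its bigraded Frobenius characteristic enumerates labelled lattice paths in a trapezoid by area and diagonal inversions. This proves the joint symmetry conjectures of Loehr and of Loehr and Remmel, and strengthens them to Schur positivity in $q$ and $t$. For large $k$ we also obtain a $q,t$-analogue of a product formula of Stanley and Wang. The proofs use neither Hilbert schemes nor Macdonald polynomials, even when $r=k=1$.
\end{abstract}

\section{Introduction}

Let $n,r,k$ be positive integers. A sequence $\pi=(\pi_1,\dots,\pi_n)$ of positive integers is an \emph{$(r,k)$-parking function} if its $i$th smallest term is at most $k+(i-1)r$ for every $i$. When $r=k=1$ these are the parking functions of Konheim and Weiss \cite{kw}. There are $k(rn+k)^{n-1}$ such sequences, and $\sn$ permutes them. Stanley and Wang \cite{sw} studied the Frobenius characteristic $\fnrk$ of this action, together with a $q$-analogue $\fnrk(q)$ that records how far $\sum\pi_i$ is from its maximum.

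For ordinary parking functions there is a theory with two parameters. Let
$$S=\cc[x_1,y_1,\dots,x_n,y_n],$$
with $\sn$ permuting the subscripts, and let $\fm$ be the ideal generated by the variables. The ring $S/\fm^{\sn}S$ of \emph{diagonal coinvariants} is graded by degree in $x$ and by degree in $y$. Haiman \cite{h2} proved that after tensoring with the sign character it affords $F_n^{(1,1)}$. Combined with his work, the shuffle theorem (conjectured in \cite{hhlru} and proved by Carlsson and Mellit \cite{cm}) expresses the two gradings by two statistics on parking functions. Our object is to find the corresponding module and character formula for every $r$ and $k$.

We first define the statistics. A \emph{letter} is a number $a+\frac1{c+1}$, where $a\in\zz$ and $c$ is a positive integer called the \emph{label}. A \emph{word} is a sequence $u=(u_1,\dots,u_n)$ of letters. We always write $a_i=\lfloor u_i\rfloor$, and $c_i$ for the label of $u_i$. Call $u$ \emph{positive} if all $u_i>0$, and call it a \emph{parking word} if moreover
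$$u_1<k\qquad\text{and}\qquad u_{i+1}\le u_i+r\quad(1\le i<n).$$
With $m_+=\max(m,0)$, set
\begin{align*}
\area(u)&=a_1+\cdots+a_n,\\
\inv(u)&=\#\{(i,j,d)\,:\,i<j,\ \ d\in\{0,\dots,r-1\},\ \ 0\le u_i-u_j+d\le r\},\\
\dinv(u)&=\inv(u)+\textstyle\sum_i(k-1-a_i)_+ .
\end{align*}
Put $z^u=z_{c_1}\cdots z_{c_n}$ and define
$$\fnrk(q,t)=\sum_{\text{parking words }u}q^{\area(u)}\,t^{\dinv(u)}\,z^u .$$

The parking words whose labels form a permutation of $1,\dots,n$ correspond bijectively to the $(r,k)$-parking functions, by the rule $\pi_{c_i}=k+(i-1)r-a_i$. They may be drawn as labelled lattice paths in a trapezoid. We have $\fnrk(q,1)=\fnrk(q)$.

These statistics are due to Loehr \cite{loehr} and to Loehr and Remmel \cite{lr}, whose parameters $(m,k)$ are our $(r,k-1)$. Their polynomials are the coefficients in $\fnrk(q,t)$ of $z_1^n$ and of $z_1z_2\cdots z_n$, respectively. They showed that the two statistics are equidistributed, and they conjectured that the polynomials are symmetric in $q$ and $t$.

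For $k=1$ the symmetry follows from the work of Carlsson and Mellit \cite{cm,mellit}. More generally, for $k\le r+1$ the paths in question are the paths under a line, which is the setting of \cite{bhmps}. For $k>r+1$ and $n\ge2$ they are not, and the usual formula from the theory of Macdonald polynomials no longer applies. For instance, the generalized $q,t$-Catalan number that \cite{ghsr} attaches to the trapezoid with $n=2$, $r=1$, $k=4$ has a negative coefficient. In this range, as far as we know, no module had been proposed, and symmetry had been proved only for unlabelled paths with very few north steps (see \cite{xz,beck}).

We now define the module. Let $\fm_i=(x_i,y_i)$ and $\fd_{ij}=(x_i-x_j,\,y_i-y_j)$, and put
$$I=I^{(r,k)}=\bigcap_i\fm_i^{\,k-1}\ \cap\ \bigcap_{i<j}\fd_{ij}^{\,r-1}\ \subseteq\ S.$$
A \emph{spline} is a family $f=(f_w)_{w\in\sn}$ of elements of $I$ such that $f_w-f_{(i\,j)w}\in\fd_{ij}^{\,r}$ for all $w$ and all $i<j$. Its \emph{trace} is
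$$\tr f=\sum_w\sgn(w)^{r-1}w^{-1}f_w\in I .$$
Let $T$ be the span of the elements $\tr(hf)$, where $h\in\fm$ and $f$ is a spline. Define
$$\mnrk=I/T,$$
where $w\in\sn$ acts by $g\mapsto\sgn(w)^r\,wg$. The group $\mathrm{GL}_2$ acts simultaneously on the pairs $(x_i,y_i)$ and preserves all the ideals above. Hence $\mnrk$ is a $\mathrm{GL}_2\times\sn$-module. Our main result is the following.

\begin{thm}\label{thm:main}
For all $n,r,k\ge1$, the bigraded Frobenius characteristic of $\mnrk$ is $\fnrk(q,t)$, where $q$ and $t$ record the degrees in $x$ and $y$. In particular, $\mnrk$ is isomorphic as an $\sn$-module to the permutation module of $(r,k)$-parking functions.
\end{thm}

The irreducible polynomial characters of $\mathrm{GL}_2$ are the Schur polynomials $s_\mu(q,t)$, so we obtain the next result at once.

\begin{cor}\label{cor:sym}
The function $\fnrk(q,t)$ is a sum of products $s_\mu(q,t)\,s_\lambda(z)$. In particular,
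$$\fnrk(q,t)=\fnrk(t,q),$$
and the conjectures of Loehr and of Loehr and Remmel hold. In the coefficient of each $s_\lambda(z)$, the coefficients of $q^d,q^{d-1}t,\dots,t^d$ form a symmetric unimodal sequence for every $d$.
\end{cor}

\begin{ex}
Let $n=2$, $r=1$, $k=4$. The parking function $(3,2)$ corresponds to the word $(2+\frac13,\,2+\frac12)$, with area $4$ and dinv $2$. Writing $[m]=(q^m-t^m)/(q-t)$, we have
$$F_2^{(1,4)}(q,t)=\bigl([8]+qt[5]+q^3t^3\bigr)s_2+\bigl([7]+q^2t^2[3]\bigr)s_{11},$$
which accounts for all $24$ parking functions.
\end{ex}

\textsc{Note.} If $g\in I$, then $f_w=\sgn(w)^{r-1}wg$ is a spline, since $(i\,j)$ acts on $\fd_{ij}^{\,r-1}/\fd_{ij}^{\,r}$ by $(-1)^{r-1}$. Its trace is $n!\,g$, and it follows that $T\supseteq\fm^{\sn}I$. Equality holds for $r=k=1$ (Proposition~\ref{prop:dr}), so Theorem~\ref{thm:main} contains the classical case. Equality fails in general, and this is why we need splines. For $n=3$, $r=1$, $k=2$, the symmetric polynomials in $I$ of degrees $3$ and $4$ form spaces of dimensions $4$ and $9$. Thus their image in $I/\fm^{\sn}I$ has dimension at least $4+(9-2\cdot4)=5$, while the corresponding multiplicity for parking functions is $4$.

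\medskip
In Sections~\ref{sec:lead} and~\ref{sec:lift} we construct a triangular basis of the splines over $\cc[y_1,\dots,y_n]$, indexed by positive words. In Section~\ref{sec:char} we choose this basis so that the relations defining $\mnrk$ are spanned by the basis elements that are not indexed by parking words. Section~\ref{sec:prod} contains the product formula.

Several of the ideas come from work on the case $k=1$. There the splines describe the equivariant homology of an affine Springer fiber, and triangular bases arise from its cell decomposition. See Goresky, Kottwitz and MacPherson \cite{gkm}, Kivinen \cite{kiv}, Carlsson and Oblomkov \cite{co}, and Carlsson and Mellit \cite{cm2}. Our quotient is modelled on one of Boixeda Alvarez and Losev \cite{bl}, who bound its dimension from above using these cells and from below using Cherednik algebras. Building a basis by crossing the walls met by a line segment is a device from Webster's work on Coulomb branches \cite{web}. We do not use any theorem from these papers.

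\section{Words and leading terms}\label{sec:lead}

Fix $N\ge n$ and allow only the labels $1,\dots,N$. Write $K=k-1$ and $\cc[y]=\cc[y_1,\dots,y_n]$. Let $E$ be a vector space with basis $e_1,\dots,e_N$. Let $P_w$ be the operator that permutes the factors of $E^{\otimes n}$ according to $w\in\sn$, and let $P_{ij}=P_{(i\,j)}$. Define the $S$-module
$$\cj=\{f\in I\otimes E^{\otimes n}\,:\,(1+P_{ij})f\in\fd_{ij}^{\,r}\otimes E^{\otimes n}\text{ for all }i<j\}.$$
We write $wf$ for the result of permuting both the variables and the tensor factors, and we put $w*f=\sgn(w)^r\,wf$. Let
$$Q=\cj\Big/\Bigl(\fm\cj+\sum_{w\in\sn}(1-w*)\cj\Bigr).$$
The \emph{degree} of a homogeneous element will mean the triple consisting of its $x$-degree, its $y$-degree, and its weight for $\mathrm{GL}(E)$.

\begin{lem}\label{lem:sw}
The bigraded $\mathrm{GL}(E)$-character of $Q$ is the bigraded Frobenius characteristic of $\mnrk$, in the variables $z_1,\dots,z_N$.
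\end{lem}

\begin{proof}
Let $e=e_1\otimes\cdots\otimes e_n$. By Schur--Weyl duality, the character of $Q$ is the Frobenius characteristic of the weight space of $Q$ having the weight of $e$, on which $\sn$ acts by permuting the labels $1,\dots,n$.

The elements of $\cj$ of this weight are the sums $f=\sum_w\sgn(w)f_w\otimes P_we$, where $(f_w)$ is a spline. The symmetrization $\sum_w w*f$ is determined by its coefficient of $e$, which is the trace of the spline. Every element of $I$ is a trace. So the weight space of $Q$ is $I/T$. Permuting the labels by $w$ changes the coefficient $g$ of $e$ in a $*$-invariant element into $\sgn(w)^r\,wg$.
\end{proof}

For a word $u$ put $[u]=x_1^{a_1}\cdots x_n^{a_n}\otimes e_{c_1}\otimes\cdots\otimes e_{c_n}$. The elements $[u]$ with $u$ positive form a $\cc[y]$-basis of $S\otimes E^{\otimes n}$. We speak of the \emph{coefficients} and the \emph{support} of an element with respect to this basis.

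Consider the hyperplanes $\eta_i-\eta_j=p$ in $\rr^n$, where $p\in\zz$. We call them \emph{walls}, and we let $s_{ij,p}$ be the corresponding reflections. Put $s_i=s_{i,i+1,0}=(i\ \,i{+}1)$. The \emph{base alcove} is the region $\eta_1>\cdots>\eta_n>\eta_1-1$. The \emph{length} $\ell(v)$ of $v\in\rr^n$ is the number of walls strictly separating $v$ from the base alcove. Thus $\ell(v)=\sum_{i<j}\ell_{ij}(v)$, where $\ell_{ij}(v)$ is the number of integers strictly between $v_i-v_j$ and $\frac12$.

The group $\zz^n\rtimes\sn$ acts on words. It also acts on $S[x_1^{-1},\dots,x_n^{-1}]\otimes E^{\otimes n}$, a translation acting as multiplication by a monomial in $x$, and we have $w[u]=[wu]$. We shall need the element
$$\rho(v)=(v_n+1,v_1,\dots,v_{n-1}),$$
which acts as a cyclic permutation followed by multiplication by $x_1$. Finally, define
$$\lambda_u=\prod_i y_i^{(K-a_i)_+}\prod_{i<j}(y_i-y_j)^{(r-\ell_{ij}(u))_+}.$$

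\begin{lem}\label{lem:facts}
Let $u$ be a word.
\begin{enumerate}
\item[(a)] We have $\deg\lambda_u=\dinv(u)$.
\item[(b)] Reflecting $u$ in a wall that strictly separates it from the base alcove decreases its length.
\item[(c)] Let $D=u_i-u_{i+1}$. If $D=0$, then $s_i\lambda_u=(-1)^r\lambda_u$. If $D>0$, then $\ell(s_iu)=\ell(u)+1$, and
$$s_i\lambda_u=\begin{cases}\pm(y_i-y_{i+1})\lambda_{s_iu},&D\le r,\\ \pm\lambda_{s_iu},&D>r.\end{cases}$$
\item[(d)] We have $\ell(\rho u)=\ell(u)$. If $a_n\ge K$, then $\rho(\lambda_u[u])=\pm\lambda_{\rho u}[\rho u]$.
\end{enumerate}
\end{lem}

\begin{proof}
If $D=u_i-u_j$, then $\ell_{ij}(u)$ is $\lceil D\rceil-1$ for $D>0$ and $\lceil-D\rceil$ for $D\le0$. In both cases the pair $i<j$ contributes $(r-\ell_{ij}(u))_+$ to $\inv(u)$. This gives (a) and (c).

For a point on no wall, (b) is a standard property of affine reflection groups \cite[Chs.~4--5]{hum}. In general, move $u$ slightly toward the base alcove, to a point $u'$ on no wall. If $s$ is the reflection, then $\ell(su)\le\ell(su')<\ell(u')=\ell(u)$.

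Part (d) holds because $\rho$ preserves the base alcove and permutes the walls, shifting their indices cyclically.
\end{proof}

A \emph{lift} of a positive word $u$ is a homogeneous element of $\cj$ of the form
$$\gamma\lambda_u[u]+(\text{terms with words of smaller length}),\qquad\gamma\in\cc\setminus\{0\}.$$
Its degree is recorded by the monomial $q^{\area(u)}t^{\dinv(u)}z^u$.

\begin{thm}\label{thm:basis}
Every positive word has a lift. Any choice of one lift for each positive word is a $\cc[y]$-basis of $\cj$.
\end{thm}

Lifts will be constructed in Section~\ref{sec:lift}. They are linearly independent by triangularity. That they span follows from the next lemma, by induction on the largest length in the support.

\begin{lem}\label{lem:div}
If $u$ has the largest length in the support of $f\in\cj$, then $\lambda_u$ divides the coefficient of $[u]$ in $f$.
\end{lem}

\begin{proof}
Divisibility by $y_i^{(K-a_i)_+}$ holds because $\fm_i^K$ is a monomial ideal. Now fix $i<j$ with $p=\ell_{ij}(u)<r$, and put $\alpha=y_i-y_j$. Let $O$ be the orbit of $u$ under the group generated by the $s_{ij,m}$, $m\in\zz$. It consists of the words that agree with $u$ outside positions $i,j$, and have the same sum and the same two labels in those positions. The ideal $\fd_{ij}$ is homogeneous in $(x_i,x_j)$. Hence the part $f'$ of $f$ supported on $O$ satisfies
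\begin{equation}\label{eq:pair}
f'\in\fd_{ij}^{\,r-1}\otimes E^{\otimes n},\qquad(1+P_{ij})f'\in\fd_{ij}^{\,r}\otimes E^{\otimes n}.
\end{equation}

For $v\in O$, the difference $v_i-v_j$ runs through $\pm(u_i-u_j)+2\zz$. If $v,v'\in O$ and $\ell_{ij}(v')=\ell_{ij}(v)-1$, then $v'=s_{ij,m}v$, where $m$ is the smallest or the largest integer strictly between $v_i-v_j$ and $\frac12$. By Lemma~\ref{lem:facts}(b), every $v\in O$ with $\ell_{ij}(v)>p$ is therefore longer than $u$. So $f'$ is supported on the words with $\ell_{ij}\le p$.

Order $O$ by $v_i-v_j$. These words form an interval with $u$ at one end. If $c_i=c_j$ there are $p+1$ of them. Otherwise there are $2p+1$, and the order of the two labels alternates along the interval. Hence, with $\zeta$ equal to $x_i/x_j$ or to $x_j/x_i$, we can write
$$\zeta^pf'=g(\zeta)\,[u]+\zeta^m\,h(\zeta)\,P_{ij}[u]$$
for some $m\in\zz$ and $g,h\in\cc[y][\zeta]$, where $\deg g\le p$ and $\deg h<p$. (Take $h=0$ if $c_i=c_j$.) The coefficient of $\zeta^p$ in $g$ is the coefficient of $[u]$ in $f$.

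By \eqref{eq:pair} we have $h\in(\zeta-1,\alpha)^{r-1}$ and $g+\zeta^mh\in(\zeta-1,\alpha)^r$ in $\cc[y][\zeta^{\pm1}]$. It follows that $g+h\in(\zeta-1,\alpha)^r$. Expand $g+h$ in powers of $\zeta-1$. The coefficient of $(\zeta-1)^p$ is divisible by $\alpha^{r-p}$, and it equals the coefficient of $\zeta^p$ in $g$.
\end{proof}

\section{The construction of lifts}\label{sec:lift}

In this section we prove the following result, which completes the proof of Theorem~\ref{thm:basis}.

\begin{prop}\label{prop:lift}
Every positive word $u$ has a lift. If $u_i<u_{i+1}\le u_i+r$ for a given $i$, then $u$ has a lift $f$ with $s_i*f=f$.
\end{prop}

The idea is to move a point from $u$ to the base alcove along a segment, imposing the conditions that define $\cj$ gradually as we go.

Let $\Delta=\prod_{i<j}(y_i-y_j)$ and $\cf=S[x_1^{-1},\dots,x_n^{-1},\Delta^{-1}]\otimes E^{\otimes n}$. We use two valuations on the fraction field of $S$. Let $\ord_{ij}$ be the order of vanishing along the subspace $x_i=x_j$, $y_i=y_j$, so that $g\in S$ lies in $\fd_{ij}^{\,m}$ if and only if $\ord_{ij}g\ge m$. Let $\nu_{ij}$ be the order of vanishing along the hyperplane $y_i=y_j$. On $\cf$ we take the minimum over the coordinates in $E^{\otimes n}$.

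For $\eta\in\rr^n$ and $\tau\ge0$ put
$$b_{ij}=\lfloor r\tau+\eta_i-\eta_j\rfloor,\qquad d_{ij}=b_{ij}+b_{ji}+1\ \ge0.$$
Let $\cf(\eta,\tau)$ be the set of all $\varphi\in\cf$ with the following properties, for all $i$ and all $j\ne i$.
\begin{enumerate}
\item[\bf I.] $\ord_{ij}\varphi\ge-1$ and $\ord_{ij}\bigl((1+P_{ij})\varphi\bigr)\ge0$.
\item[\bf II.] $\nu_{ij}\varphi\ge-\lceil d_{ij}/2\rceil$. If $d_{ij}$ is odd, then also $\nu_{ij}\bigl((1-s_{ij,p})\varphi\bigr)\ge-\lfloor d_{ij}/2\rfloor$, where $p=(b_{ij}-b_{ji})/2$.
\item[\bf III.] Every word $v$ in the support of $\varphi$ has $\lfloor v_i\rfloor\ge\lfloor\eta_i\rfloor$, and its coefficient vanishes along $y_i=0$ to order at least $\lfloor\eta_i+K\tau\rfloor-\lfloor v_i\rfloor$.
\end{enumerate}
This set is a $\cc[y]$-module, since $y_i-y_j$ divides $g-(i\,j)g$ for $g\in\cc[y]$. The definition is equivariant:
\begin{equation}\label{eq:equiv}
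w\,\cf(\eta,\tau)=\cf(w\eta,\tau)\qquad\text{for all }w\in\zz^n\rtimes\sn.
\end{equation}

Property II becomes weaker when $b_{ij}$ rises by one. If it holds for $\varphi$ and then $b_{ij}$ falls by one, it holds for $(y_i-y_j)\varphi$. Both statements are immediate for each parity of $d_{ij}$. The next lemma tells us what to do at a wall.

\begin{lem}\label{lem:wall}
If $\eta_i-\eta_j=p\in\zz$, then the operator $\partial=(y_i-y_j)^{-1}(1-s_{ij,p})$ maps $\cf(\eta,\tau)$ into itself.
\end{lem}

\begin{proof}
Put $s=s_{ij,p}$ and let $\varphi\in\cf(\eta,\tau)$. Since $s$ fixes $\eta$, equation~\eqref{eq:equiv} gives $(1-s)\varphi\in\cf(\eta,\tau)$. Division by $y_i-y_j$ preserves III. It also preserves I and II for all pairs other than $\{i,j\}$, since $y_i-y_j$ is a unit for the valuations concerned.

For the pair $\{i,j\}$ we have $b_{ij}=\lfloor r\tau\rfloor+p$ and $b_{ji}=\lfloor r\tau\rfloor-p$. So $d_{ij}$ is odd and the reflection in II is $s$. Hence $\nu_{ij}(\partial\varphi)\ge-\lceil d_{ij}/2\rceil$. Since $s$ fixes $\partial\varphi$, Property II follows.

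For Property I write $s=s'P_{ij}$, where $s'g=(x_i/x_j)^p\,(i\,j)g$ acts only on the scalars. If $\ord_{ij}g\ge m$, then $\ord_{ij}(s'g-(-1)^mg)\ge m+1$. This is clear for polynomials, and it persists when we invert the $x_l$ and $\Delta$, because $\ord_{ij}\Delta=1$ and $(i\,j)\Delta=-\Delta$. Now write $\varphi=\varphi_++\varphi_-$ with $P_{ij}\varphi_\pm=\pm\varphi_\pm$. These two parts have orders at least $0$ and $-1$. The corresponding parts of $(1-s)\varphi$ are $(1-s')\varphi_+$ and $(1+s')\varphi_-$, of orders at least $1$ and $0$. Dividing by $y_i-y_j$ gives I.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lift}]
Choose $1>o_1>\cdots>o_n>0$ such that $1,o_1,\dots,o_n$ are linearly independent over $\mathbb{Q}$. Let $\eta=(1-\tau)u+\tau o$ for $0<\tau\le1$. Each of the functions
\begin{equation}\label{eq:fns}
\eta_i-\eta_j,\qquad r\tau+\eta_i-\eta_j,\qquad\eta_i,\qquad\eta_i+K\tau\qquad(i\ne j)
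\end{equation}
is a nonconstant affine function of $\tau$, and none is an integer at $\tau=1$. Since $u$ is rational, the choice of $o$ ensures that at a time $\tau>0$ when $\eta_i-\eta_j$ is an integer, no other function in the list is, apart from $\eta_j-\eta_i$.

For small $\tau$ we have $\varphi=[u]\in\cf(\eta,\tau)$. As $\tau$ increases, we change $\varphi$ by three rules.
\begin{enumerate}
\item[(1)] When $\eta$ crosses a wall, apply the operator $\partial$ of Lemma~\ref{lem:wall}.
\item[(2)] When some $b_{ij}$ falls, multiply by $y_i-y_j$.
\item[(3)] When some $\lfloor\eta_i+K\tau\rfloor$ rises, multiply by $y_i$.
\end{enumerate}
Since $u$ is positive, $\lfloor\eta_i\rfloor$ never rises. All remaining changes weaken the conditions. So $\varphi\in\cf(\eta,\tau)$ throughout.

At $\tau=1$ we have $d_{ij}=2r$, $\lfloor\eta_i\rfloor=0$ and $\lfloor\eta_i+K\tau\rfloor=K$. Put $f=\Delta^r\varphi$. By II and III, $f$ lies in $\fm_i^K\otimes E^{\otimes n}$ for all $i$. By I, it then lies in $\cj$. It is clearly homogeneous.

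\smallskip
\emph{The support.} Let $\ell(v,\eta)$ be the number of walls strictly separating $v$ from $\eta$. We claim that between crossings, $\ell(v,\eta)<\ell(u,\eta)$ for all $v\ne u$ in the support of $\varphi$. Let $\eta^-$ and $\eta^+$ be the positions just before and just after crossing a wall with reflection $s$. Then
$$\ell(u,\eta^+)=\ell(u,\eta^-)+1,\qquad\ell(v,\eta^+)\le\ell(v,\eta^-)+1,\qquad\ell(sv,\eta^+)=\ell(v,\eta^-)$$
for every word $v$. The claim follows by induction. We also see that $u$ is not in the support of $s\varphi$, so rule (1) simply divides the coefficient of $[u]$ by $y_i-y_j$.

\smallskip
\emph{The coefficient of $[u]$.} The function $\eta_i+K\tau$ runs from $u_i$ to $K+o_i$, so rule (3) contributes $y_i^{(K-a_i)_+}$. Now let $i<j$, and put $D=u_i-u_j$, $\epsilon=o_i-o_j$ and $p=\ell_{ij}(u)$. Rule (1) divides by $y_i-y_j$ exactly $p$ times. The two functions relevant to rule (2) run from $D$ to $r+\epsilon$ and from $-D$ to $r-\epsilon$. If $D>0$, the rule is used once for each integer $m$ with $r<m<D$. If $D\le0$, it is used once for each integer $m$ with $r\le m<-D$. In both cases it is used $(p-r)_+$ times. The exponent of $y_i-y_j$ in the coefficient of $[u]$ in $f$ is therefore
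$$r-p+(p-r)_+=(r-p)_+ .$$
Hence this coefficient is $\pm\lambda_u$, and $f$ is a lift of $u$.

\smallskip
\emph{Invariance.} Suppose that $u_i<u_{i+1}\le u_i+r$. Choose $o$ very close to a point $o'\in(0,1)^n$ whose coordinates decrease strictly, except that $o'_i=o'_{i+1}$. Then the wall $\eta_i=\eta_{i+1}$ is crossed at a time close to $1$. From that time on, the only functions in \eqref{eq:fns} that can be integers are $\pm(\eta_i-\eta_{i+1})$ and $r\tau\pm(\eta_i-\eta_{i+1})$. Rule (2) is never used for this pair, since $\ell_{i,i+1}(u)\le r$. So the last operator applied is $(y_i-y_{i+1})^{-1}(1-s_i)$. Thus $s_i\varphi=\varphi$, that is, $s_i*f=f$.
\end{proof}

\begin{ex}
Let $n=2$, $r=k=1$, $(a_1,a_2)=(0,2)$ and $c_1=c_2$. We omit the tensor factor. The rules are used in the order (1), (2), (1), giving
$$x_2^2\ \longmapsto\ \frac{x_2^2-x_1x_2}{y_1-y_2}\ \longmapsto\ x_2^2-x_1x_2\ \longmapsto\ \frac{x_2^2-x_1^2}{y_1-y_2}.$$
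The lift is $x_2^2-x_1^2$.
\end{ex}

\section{The character of $\mnrk$}\label{sec:char}

Let $V=\cj/(y_1,\dots,y_n)\cj$. By Theorem~\ref{thm:basis}, any choice of lifts gives a basis of $V$. Let $V_0$ be the image of $x_1\cj$ in $V$. For $1\le i<n$ let $V_i$ be the $(-1)$-eigenspace of $s_i*$ on $V$. The submodules $x_j\cj$ are permuted transitively by $\sn$, so
\begin{equation}\label{eq:Q}
Q=V/(V_0+V_1+\cdots+V_{n-1}).
\end{equation}

Call a positive word $u$ \emph{$0$-bad} if $a_1\ge k$. For $1\le i<n$, call it \emph{$i$-bad} if $u_{i+1}>u_i+r$. The parking words are the positive words that are not $i$-bad for any $i$. Lemma~\ref{lem:facts}(d) shows that
\begin{equation}\label{eq:rot}
\text{if $u$ is $0$-bad and $f$ is a lift of $\rho^{-1}u$, then $\rho f$ is a lift of $u$ lying in $x_1\cj$.}
\end{equation}
Theorem~\ref{thm:main} is a consequence of the following two lemmas.

\begin{lem}\label{lem:dim}
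For $0\le i<n$, the dimension of $V_i$ in each degree is the number of $i$-bad words of that degree.
\end{lem}

\begin{lem}\label{lem:adapt}
Every positive word $u$ has a lift whose image lies in $V_i$ for all $i$ such that $u$ is $i$-bad.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take the basis of $V$ given by Lemma~\ref{lem:adapt}. By Lemma~\ref{lem:dim}, each $V_i$ is spanned by the basis elements indexed by the $i$-bad words. By \eqref{eq:Q}, the lifts of the parking words form a basis of $Q$. Now apply Lemma~\ref{lem:sw}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:dim}]
First let $i=0$. Choose lifts $f_u$, with $f_u\in x_1\cj$ when $u$ is $0$-bad, as \eqref{eq:rot} allows. Let $\cj'=\cj\cap(\fm_1^k\otimes E^{\otimes n})$. This module contains $x_1\cj$ and $y_1\cj$. Suppose that $u$ has the largest length in the support of an element of $\cj'$, and that $u$ is not $0$-bad. The coefficient of $[u]$ is divisible by $\lambda_u$ and by $y_1^{k-a_1}$, hence by $y_1\lambda_u$. By Lemma~\ref{lem:div} and induction on length, $\cj'$ is therefore spanned over $\cc[y]$ by the $f_u$ with $u$ $0$-bad, together with the $y_1f_u$ for the other $u$. So the former give a basis of $V_0$.

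Now let $i\ge1$. Write $s$ for $s_i*$, and put $\alpha=y_i-y_{i+1}$ and $L(v)=\ell(v)+\ell(s_iv)$. The positive words fall into orbits $\{u,u'\}$, where $u'=s_iu$ and $D=u_i-u_{i+1}\ge0$. For each orbit choose any lift $f_u$. If $D>r$, take $f_{u'}=sf_u$, which is a lift of $u'$ by Lemma~\ref{lem:facts}(c). If $0<D\le r$, take a lift $f_{u'}$ fixed by $s$, using Proposition~\ref{prop:lift}.

We claim that every word $v\notin\{u,u'\}$ in the support of $f_u$ or $f_{u'}$ has $L(v)<L(u)$. For $f_u$ we have $L(v)\le2\ell(v)+1<2\ell(u)\le L(u)$, and this also covers $sf_u$. If $f_{u'}$ is fixed by $s$, then both $v$ and $s_iv$ lie in its support, so $L(v)\le2\ell(u)<L(u)$. This proves the claim.

It follows that an element of $\cj$ supported on words with $L<m$ is a $\cc[y]$-combination of the lifts of such words. Hence the matrix of $s$ on $V$ is block triangular, with one diagonal block for each orbit. We compute the blocks, writing $\equiv$ for equality modulo words with $L<L(u)$.

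\smallskip
Case 1: $D=0$. Then $sf_u\equiv f_u$ by Lemma~\ref{lem:facts}(c).

\smallskip
Case 2: $0<D\le r$. Put $g=\lambda_{u'}[u']$. After rescaling we have $f_{u'}\equiv g+sg$ and, by Lemma~\ref{lem:facts}(c), $f_u\equiv\alpha\,sg$. Thus $sf_u\equiv-\alpha g\equiv f_u-\alpha f_{u'}$. Since $\alpha$ acts as zero on $V$, the block is the identity.

\smallskip
Case 3: $D>r$. Then $s$ interchanges $f_u$ and $f_{u'}$, so the block has eigenvalues $1$ and $-1$.

\smallskip
The involution $s$ is diagonalizable. Hence the dimension of $V_i$ in a given degree is the number of orbits of that degree in Case 3. Each such orbit contains exactly one $i$-bad word, and the other orbits contain none.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:adapt}]
Let $B$ be the set of $i\ge1$ for which $u$ is $i$-bad. Let $G$ be the Young subgroup generated by the $s_i$ with $i\in B$, let $w_0$ be its longest element, and let $m$ be the number of inversions of $w_0$. On each block of $G$, the word $v=w_0u$ decreases in steps larger than $r$. Applying Lemma~\ref{lem:facts}(c) along a reduced word for $w_0$ gives
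$$\ell(u)=\ell(v)+m,\qquad w_0\lambda_v=\pm\lambda_u.$$
Let $f_v$ be a lift of $v$, and put
$$f=\sum_{w\in G}\sgn(w)\,w*f_v .$$
A permutation raises the length of a word by at most its number of inversions. So the only term of $f$ of length at least $\ell(u)$ comes from applying $w_0$ to the leading term of $f_v$. Thus $f$ is a lift of $u$, and $s_i*f=-f$ for all $i\in B$. If $u$ is not $0$-bad we are done.

Suppose that $u$ is $0$-bad, and let $\{1,\dots,j\}$ be the first block of $G$. Then $a_1,\dots,a_j\ge k$. Apply the construction above to the positive word
$$\rho^{-j}u=(u_{j+1},\dots,u_n,\,u_1-1,\dots,u_j-1),$$
obtaining a lift $f$. By $j$ applications of \eqref{eq:rot}, the element $\rho^jf$ is a lift of $u$ lying in $x_1\cj$.

Let $i\in B$. Then $i\ne j$, so $\rho^{-j}s_i\rho^j=s_{i'}$, where $1\le i'<n$ and $i'\equiv i-j\pmod n$. The word $\rho^{-j}u$ is $i'$-bad, so $s_{i'}*f=-f$. Hence $s_i*\rho^jf=-\rho^jf$.
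\end{proof}

The part of $\cj$ of weight $z_1^n$ is $I^{(r+1,k)}\otimes e_1^{\otimes n}$. Counting the weakly increasing $(r,k)$-parking functions (see \cite[Thm.~2.1]{sw}), we obtain a description of Loehr's polynomial that does not mention splines.

\begin{cor}
Let $J=\bigcap_i\fm_i^{\,k-1}\cap\bigcap_{i<j}\fd_{ij}^{\,r}$. The $\sgn^r$-isotypic part of the space $J/\fm J$ of minimal generators has dimension
$$\frac{k}{(r+1)n+k}\binom{(r+1)n+k}{n},$$
and its bigraded Hilbert series is the coefficient of $z_1^n$ in $\fnrk(q,t)$.
\end{cor}

\noindent{\bf A special case.} We check that our module is the classical one when $r=k=1$.

\begin{prop}\label{prop:dr}
The module $M_n^{(1,1)}$ is $S/\fm^{\sn}S$, tensored with the sign character.
\end{prop}

\begin{proof}
Let $R=\cc[x,y]$ and $U=R\otimes E$, so that $S\otimes E^{\otimes n}=U^{\otimes n}$. The $*$-invariants of $\cj$ are the alternating tensors $\Lambda^nU$, where exterior powers are taken over $\cc$. By the proof of Lemma~\ref{lem:sw}, it suffices to show that the $*$-symmetrization of $hf$ lies in $\fm^{\sn}\Lambda^nU$ whenever $h\in\{x_1,y_1\}$ and $f\in\cj$. By averaging, we may assume that $f$ is alternating in the last $n-1$ factors.

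Multiplication $R\otimes U\to R\otimes E$ is a split surjection of free $R$-modules. So its Koszul complex
$$R\otimes\Lambda^nU\longrightarrow R\otimes E\otimes\Lambda^{n-1}U\longrightarrow R\otimes\mathrm{Sym}^2E\otimes\Lambda^{n-2}U$$
is exact in the middle. Up to a nonzero scalar, the second map sends $f$ to the restriction of $(1+P_{12})f$ to $x_1=x_2$, $y_1=y_2$, which is zero. Hence $f$ is in the image of the first map. That is, $f=\sum_jh_j(x_1,y_1)\,g_j$ with $g_j\in\Lambda^nU$. The symmetrization of $hf$ is then $\sum_j\bigl(\sum_ww(hh_j)\bigr)g_j$, as required.
\end{proof}

\section{A product formula}\label{sec:prod}

Stanley and Wang \cite[\S3]{sw} showed that $\sum_n\fnrk(q)X^n=\prod_{i=0}^{k-1}\mathcal{P}(q^iX)$, where $\mathcal{P}(X)$ is the series for $k=1$. Equivalently, this sum equals $\mathcal{A}(X)/\mathcal{A}(q^kX)$ with $\mathcal{A}(X)=\prod_{i\ge0}\mathcal{P}(q^iX)$. In this form their formula has a $q,t$-analogue for large $k$, in which interchanging $q$ and $t$ interchanges the two factors.

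Call a word \emph{admissible} if $u_{i+1}\le u_i+r$ for all $i$. Put $A_0=1$ and
$$A_n(q,t)=\sum_uq^{\area(u)}\,t^{\inv(u)}\,z^u,$$
summed over all positive admissible words with $n$ letters. This series does not depend on $k$.

\begin{thm}
Each $A_n$ is a rational function of $q$ and $t$. If $k\ge r(n-1)$, then
$$\fnrk(q,t)=\sum_{j=0}^nq^{(k-1)j}\,t^{(k-1)(n-j)}\,A_j(t/q,\,q)\,A_{n-j}(q/t,\,t).$$
\end{thm}

\begin{proof}
Cut an admissible word at each place where every earlier letter exceeds every later letter by more than $r$. Call the pieces \emph{blocks}. Letters in different blocks contribute nothing to $\inv$. An admissible word cannot rise across a gap larger than $r$ in its set of letters. So two letters of a block with $m$ letters differ by at most $(m-1)r$. Up to integer translation there are thus finitely many blocks with $m$ letters. Normalize these \emph{shapes} to have their smallest letter in $(0,1)$.

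Fix shapes $\beta_1,\dots,\beta_p$ with $m_1,\dots,m_p$ letters, where $\sum m_i=n$. For $h\in\zz^p$, the translates $\beta_i+h_i$ are the blocks of a parking word if and only if the following conditions hold.
\begin{enumerate}
\item[$C_0$:] The first letter of $\beta_1+h_1$ is less than $k$.
\item[$C_i$:] $\min(\beta_i+h_i)>\max(\beta_{i+1}+h_{i+1})+r$, for $0<i<p$.
\item[$C_p$:] $h_p\ge0$.
\end{enumerate}
For $i\ge1$, condition $C_i$ is a lower bound on $g_i=h_i-h_{i+1}$, where $h_{p+1}=0$. In $A_n$ only $C_1,\dots,C_p$ are imposed, so $A_n$ is a finite sum of products of geometric series.

Give each $h\in\zz^p$ the weight $\prod_it^{\inv(\beta_i)}z^{\beta_i}$, multiplied by one factor for each letter. If the letter has integer part $a$, this factor is $q^at^{(K-a)_+}$ in the first block and $q^at^{K-a}$ in the others. For a parking word this is its weight in $\fnrk(q,t)$. Let $\chi_i$ be the indicator function of $C_i$. Then
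\begin{equation}\label{eq:tele}
\prod_{i=0}^p\chi_i-\prod_{i=0}^p(\chi_i-1)=\sum_{l=0}^p\chi_0\cdots\chi_{l-1}\,(\chi_{l+1}-1)\cdots(\chi_p-1).
\end{equation}
If $C_1,\dots,C_p$ all fail, then every letter is less than $(n-1)r\le k$. Hence the second product on the left vanishes. For the same reason, in the term $l=0$ every letter has the factor $q^at^{K-a}$.

Multiply \eqref{eq:tele} by the weight and sum over $h$. In each term on the right the $h_i$ are bounded above, so the sum converges for $|t/q|<1$. The $l$th term is the product of a sum over $h_1,\dots,h_l$ and a sum over $g_{l+1},\dots,g_p$. Put $j=m_1+\cdots+m_l$.

Translating by $K$ shows that the first sum is $q^{Kj}$ times a rational function independent of $K$. In the second sum we use the identity of rational functions $-\sum_{g<\gamma}X^g=\sum_{g\ge\gamma}X^g$ once for each $g_i$. This turns it into $t^{K(n-j)}$ times the contribution of $\beta_{l+1},\dots,\beta_p$ to $A_{n-j}(q/t,t)$. Summing over all shapes gives
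$$\fnrk(q,t)=\sum_{j=0}^nq^{Kj}\,t^{K(n-j)}\,B_j(q,t)\,A_{n-j}(q/t,t),$$
where $B_0=1$ and the $B_j$ are rational functions independent of $n$ and $k$.

By Corollary~\ref{cor:sym}, the right-hand side is symmetric in $q$ and $t$ for all large $K$. The sequences $(q^jt^{n-j})^K$, $0\le j\le n$, are linearly independent. Comparing the coefficients of $q^{Kn}$ gives $B_n(q,t)=A_n(t/q,q)$ for every $n$.
\end{proof}

\textsc{Note.} Our proof of Corollary~\ref{cor:sym} is not bijective, and it would be interesting to have an involution that interchanges the two statistics for $k>r+1$. Armstrong, Loehr and Warrington \cite{alw} have conjectured a similar symmetry for trapezoids of arbitrary rational slope. The modules $\cf(\eta,\tau)$ with $r\tau\notin\zz$ are the obvious place to look for a proof, but their definition is not invariant under $\mathrm{GL}_2$, and we leave this case open.

\begin{thebibliography}{99}

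\bibitem{alw} D. Armstrong, N. A. Loehr and G. S. Warrington, Sweep maps: a continuous family of sorting algorithms, \emph{Adv. Math.} 284 (2015), 159--185.

\bibitem{beck} M. Beck, M. Hanada, M. Hlavacek, J. Lentfer, A. R. Vindas-Mel\'endez and K. Waddle, Polyhedral geometry of refined $q,t$-Catalan numbers, arXiv:2407.21226.

\bibitem{bhmps} J. Blasiak, M. Haiman, J. Morse, A. Pun and G. H. Seelinger, A shuffle theorem for paths under any line, \emph{Forum Math. Pi} 11 (2023), e5.

\bibitem{bl} P. Boixeda Alvarez and I. Losev, Affine Springer fibers, Procesi bundles, and Cherednik algebras, arXiv:2104.09543.

\bibitem{cm} E. Carlsson and A. Mellit, A proof of the shuffle conjecture, \emph{J. Amer. Math. Soc.} 31 (2018), 661--697.

\bibitem{cm2} E. Carlsson and A. Mellit, GKM spaces, and the signed positivity of the nabla operator, preprint, 2021.

\bibitem{co} E. Carlsson and A. Oblomkov, Affine Schubert calculus and double coinvariants, preprint, 2018.

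\bibitem{gkm} M. Goresky, R. Kottwitz and R. MacPherson, Homology of affine Springer fibers in the unramified case, \emph{Duke Math. J.} 121 (2004), 509--561.

\bibitem{ghsr} E. Gorsky, G. Hawkes, A. Schilling and J. Rainbolt, Generalized $q,t$-Catalan numbers, arXiv:1905.10973.

\bibitem{hhlru} J. Haglund, M. Haiman, N. Loehr, J. B. Remmel and A. Ulyanov, A combinatorial formula for the character of the diagonal coinvariants, \emph{Duke Math. J.} 126 (2005), 195--232.

\bibitem{h2} M. Haiman, Vanishing theorems and character formulas for the Hilbert scheme of points in the plane, \emph{Invent. Math.} 149 (2002), 371--407.

\bibitem{hum} J. E. Humphreys, \emph{Reflection Groups and Coxeter Groups}, Cambridge University Press, 1990.

\bibitem{kiv} O. Kivinen, Unramified affine Springer fibers and isospectral Hilbert schemes, \emph{Selecta Math.} 26 (2020).

\bibitem{kw} A. G. Konheim and B. Weiss, An occupancy discipline and applications, \emph{SIAM J. Appl. Math.} 14 (1966), 1266--1274.

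\bibitem{loehr} N. A. Loehr, Trapezoidal lattice paths and multivariate analogues, \emph{Adv. in Appl. Math.} 31 (2003), 597--629.

\bibitem{lr} N. A. Loehr and J. B. Remmel, Conjectured combinatorial models for the Hilbert series of generalized diagonal harmonics modules, \emph{Electron. J. Combin.} 11 (2004), \#R68.

\bibitem{mellit} A. Mellit, Toric braids and $(m,n)$-parking functions, \emph{Duke Math. J.} 170 (2021), 4123--4169.

\bibitem{sw} R. P. Stanley and Y. Wang, Some aspects of $(r,k)$-parking functions, arXiv:1604.07897.

\bibitem{web} B. Webster, Koszul duality between Higgs and Coulomb categories $\mathcal{O}$, preprint, 2016.

\bibitem{xz} G. Xin and Y. Zhang, The $q,t$-symmetry of the generalized $q,t$-Catalan number $C_{(k_1,k_2,k_3)}(q,t)$ and $C_{(k,k,k,k)}(q,t)$, arXiv:2104.04338.

\end{thebibliography}

\end{document}
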